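\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathbf e}
\newcommand{\cH}{\mathcal H}
\newcommand{\fraka}{\mathfrak a}
\newcommand{\bs}{\backslash}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Sp}{\mathrm{Sp}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{Dimensions of spaces of holomorphic cusp forms on bounded symmetric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a dimension formula for holomorphic cusp forms with respect to any neat irreducible arithmetic group acting on a bounded symmetric domain.
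Each cusp contributes a single special value of the zeta function of its cone.
This establishes the formula expected for tube domains and extends it to all domains, in every $\Q$-rank.
\end{abstract}

\section{Introduction}

Let $D$ be a bounded symmetric domain and $\Gamma$ a neat arithmetic group acting on it.
When $\Gamma\bs D$ is compact, the dimension of the space of holomorphic automorphic forms of large weight is the volume times a formal degree, by Hirzebruch \cite{Hir} and Langlands \cite{Lgl}.
Otherwise the cusps give correction terms, and it is a classical problem to determine them.

The model case is that of Siegel modular forms.
Degree two was settled by Morita \cite{Mor}, Christian and Yamazaki, and degree three by Tsushima \cite{Tsu}.
In general degree, Shintani \cite{Shi} expressed the contribution of the central unipotent elements to the trace formula by special values of zeta functions of symmetric matrices.
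It was conjectured that this contribution is already the whole dimension (cf.~Ibukiyama--Saito \cite{IS}).
Wakatsuki \cite{Wak} proved the conjecture, and his result has the following shape.

\begin{thm}[Wakatsuki]
Let $\Gamma\subset\Sp_{2n}(\Q)$ be a neat arithmetic subgroup.
For large $k$, the dimension of the space of Siegel cusp forms of weight $k$ is a sum over the $\Gamma$-classes of rational boundary components.
A component of degree $n-j$ contributes an explicit polynomial in $k$ times the value at $j-n$ of a Shintani zeta function of positive definite matrices of size $j$.
\end{thm}

Every cusp of every arithmetic quotient carries a self-dual homogeneous cone with a lattice, and hence a zeta function.
The expectation that these zeta functions give the dimension for all tube domains goes back to Satake and Ibukiyama (cf.~\cite{SO,Ibu}).
We prove it, together with its extension to domains which are not of tube type.

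We state the result here for irreducible $D$ and scalar weights.
Let $n$ be the rank of $D$, let $a,b$ be its characteristic multiplicities, and let $g=2+a(n-1)+b$ be its genus.
A homogeneous line bundle has weight $k$ if its $g$-th power is the $k$-th power of the canonical bundle.
Let $S_k(\Gamma)$ be the corresponding space of cusp forms.

Let $F$ be a rational boundary component of rank $n-j$.
We denote by $W_F$ the unipotent radical of its stabilizer, by $U_F$ the center of $W_F$, and by $\overline\Gamma_F$ the group of automorphisms of $U_F$ induced by the stabilizer of $F$ in $\Gamma$.
The space $U_F$ contains a symmetric cone of rank $j$.
Put
\[
\zeta_F(s)=\sum_T\det(T)^{-s},\qquad m_j=a(n-j)+b,
\]
where $T$ runs, modulo $\overline\Gamma_F$, over the points of the dual lattice of $\Gamma\cap U_F$ in the open dual cone, and $\det$ is the Jordan norm.
The commutator and $T$ define an alternating form on $(\Gamma\cap W_F)/(\Gamma\cap U_F)$.
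Its Pfaffian has absolute value $c_F\det(T)^{m_j}$ with a constant $c_F$.
Let $X_F$ be the quotient of $F$ by the elements of its stabilizer in $\Gamma$ which centralize $U_F$.
We normalize the invariant measure on $F$ to agree with the Lebesgue measure at the origin of the bounded realization, where minimal tripotents have length one.
For $F=D$ we put $c_F=\zeta_F=1$.

\begin{thm}\label{intro}
Let $D$ be irreducible and $\Gamma$ a neat arithmetic group.
If $k>g$, we have
\[
\dim S_k(\Gamma)=\sum_{F}c_F\,\zeta_F(-m_j)\,\frac{\vol(X_F)}{\pi^{\dim F}}
\prod_{l=j}^{n-1}\frac{\boldsymbol\Gamma\!\left(k-\frac{la}{2}\right)}{\boldsymbol\Gamma\!\left(k-\frac{la}{2}-\frac{\dim F}{n-j}\right)}.
\]
Here, $F$ runs over the $\Gamma$-classes of rational boundary components including $D$, the rank of $F$ is $n-j$, and $\boldsymbol\Gamma$ is the gamma function.
\end{thm}

This covers Hermitian and quaternionic modular forms of every degree, orthogonal modular forms, and both exceptional domains.
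The main theorem, Theorem \ref{main}, also covers vector valued forms and reducible domains such as those of Hilbert--Siegel modular forms.

Outside the Siegel case, such formulas were known mainly in low rank.
Hilbert modular forms were treated by Shimizu \cite{Smz}, and isolated cusps by Satake, Ogata and Ishida (cf.~\cite{SO,Ish}).
In arbitrary rank, Stern \cite{St1,St2} obtained $L^2$-index and Lefschetz formulas by heat kernel methods, with boundary terms involving Sato--Shintani zeta functions.
Arthur's formula \cite{Ar2} gives the sum of the multiplicities over an $L$-packet of discrete series, and does not isolate the holomorphic member.
To our knowledge, the formula below is new for general $\Gamma$.

The proof uses no classification of unipotent conjugacy classes.
Both sides are polynomials in the weight, so it suffices to compare them up to an error tending to zero.
We cut $D$ into the tiles of reduction theory.
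On each tile, the Bergman kernel of $\Gamma\bs D$ can be replaced by that of $(\Gamma\cap U_F)\bs D$ for a suitable $F$, because the remaining terms are exponentially small or have constant term zero along $W_F$.
The same replacement applies to the integrals which represent the zeta functions.
The two resulting expressions agree by Lagrange's interpolation identity.
For Riemann surfaces, the comparison of Bergman kernels with a model at the cusp in large weight is due to Auvray--Ma--Marinescu \cite{AMM}.

\section{Notation}

\subsection{Basic notation}

Let $\mathbf G$ be a connected almost $\Q$-simple group over $\Q$, put $G=\mathbf G(\R)^0$, and let $K$ be a maximal compact subgroup.
We assume that $D=G/K$ is Hermitian, and write $o$ for its base point, $d$ for its distance and $\mu$ for an invariant measure.
Let $\Gamma\subset\mathbf G(\Q)\cap G$ be a neat arithmetic subgroup.
It need not be a congruence subgroup.
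The compact case being known, we assume that $\mathbf G$ is isotropic.
We identify rational subgroups with their real points in $G$, put $\Gamma_H=\Gamma\cap H$, and write $\e(x)=\exp(2\pi\sqrt{-1}\,x)$.

Fix an irreducible representation $\tau$ of $K$.
The holomorphic Hermitian bundle $V_\tau=G\times_K\tau$ extends to a $\mathbf G(\C)$-homogeneous bundle on the compact dual.
Let $\kappa$ be the character of $K$ for which $V_\kappa$ is the canonical bundle, and put $\tau_k=\tau\otimes\kappa^k$.
We denote by $S(\Gamma,\tau)$ the space of $\Gamma$-invariant holomorphic cuspidal sections of $V_\tau$.

Until the main theorem, $k$ is a sufficiently large integer.
The letters $c$ and $C$ denote positive constants, independent of $k$, which may change from line to line.

\subsection{Rational boundary components}\label{bdry}

The following facts are in \cite[Chap.~III]{AMRT} and \cite[Chap.~III]{Sat}.
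Let $F$ be a proper rational boundary component, $P_F$ its stabilizer, $W=W_F$ the unipotent radical and $U=U_F$ the center of $W$.
There is an open self-dual homogeneous cone $C_F\subset U$, and $D$ is a Siegel domain of the third kind:
\[
D=\{(z,w,v)\in U_\C\times\C^m\times F\mid \Phi_F(z,w,v):=\operatorname{Im}z-L_v(w)\in C_F\}.
\]
Here, $2m=\dim W/U$, the domain $F$ is in its bounded realization, $L_v$ is a real quadratic map, and $o=(\sqrt{-1}\,y_0,0,0)$.
The map $\Phi_F\colon D\to C_F$ is $P_F$-equivariant and $U_\C$ acts by translations in $z$.

Take the Levi subgroup of $P_F$ stable under the Cartan involution at $o$.
Let $G_F$ be the identity component of the centralizer of $U$ in it, and put $K_F=K\cap G_F$.
Then $F=G_F/K_F$, and the Jacobi group $J_F=G_F\ltimes W$ is transitive on the fibers of $\Phi_F$.
The group $K_F$ acts linearly on $(w,v)$, and its center contains a circle acting with positive weights on both variables.
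The linear part $G_F^\ell$ of the Levi subgroup acts linearly on $(z,w)$, fixes $v$, and is transitive on $C_F$.
Let $\omega_F$ be the character of $K_F$ on $dw_1\wedge\dots\wedge dw_m$.
Thus $\omega_F=\kappa|_{K_F}\otimes\kappa_F^{-1}$, where $\kappa_F$ defines the canonical bundle of $F$.

Let $\Gamma'_F$ be the centralizer of $U$ in $\Gamma_{P_F}$, and put
\[
\overline\Gamma_F=\Gamma_{P_F}/\Gamma_F',\qquad X_F=\Gamma'_F\bs F.
\]
By neatness, $\Gamma'_F/\Gamma_W$ acts freely on $F$, and $\overline\Gamma_F$ acts freely on the open dual cone $C_F^*$.
The volume of $X_F$ is finite.
We regard $D$ as a boundary component with $P_D=G$ and $W_D=U_D=1$.

\subsection{Zeta functions of cones}

Let $\Delta$ and $\Delta^*$ be positive functions on $C_F$ and $C_F^*$ with
\[
\Delta(py)=|\det\nolimits_Up|\,\Delta(y),\qquad \Delta^*(T\circ p)=|\det\nolimits_Up|\,\Delta^*(T)\qquad(p\in P_F).
\]
They are unique up to scalars.
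Let $\mathcal T_F$ be the set of $T\in C_F^*$ which are integral on $\Gamma_U$.
For $T\in C_F^*$, the alternating form $T([\cdot,\cdot])$ on $W/U$ is non-degenerate.
We denote by $\Pf(T)$ the absolute value of its Pfaffian in a basis of $\Gamma_W/\Gamma_U$, with $\Pf(T)=1$ if $W=U$.
Put
\[
Z_F(s)=\sum_{T\in\mathcal T_F/\overline\Gamma_F}\Pf(T)\,\Delta^*(T)^{-s},\qquad Z_D(s)=1.
\]
The rational characters of the maximal parabolic subgroup $P_F$ form a group of rank one.
Hence $\Pf$ is a constant times a power of $\Delta^*$, and $Z_F$ is the usual zeta function of the cone up to a constant and an affine change of variable.
Its convergence and continuation will follow from our arguments.

\subsection{Parabolic subgroups and tiles}\label{tiles}

A rational parabolic subgroup $Q$ is the stabilizer of a unique chain $D=F_0,F_1,\dots,F_p$ of rational boundary components, each in the boundary of the preceding one.
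Write $U_i,W_i,C_i$ for the objects attached to $F_i$.
For $i\le j$ we have $U_i\subset U_j$ and $C_i\subset\overline{C_j}$.
Let $N_Q$ be the unipotent radical and $A_Q=\exp\fraka_Q$ the split component of a rational Levi subgroup.

The rational root system is of type $C$ or $BC$ (cf.~\cite[\S\S2--3]{BB}).
Consequently, there are coordinates $t=(t_1,\dots,t_p)$ on $\fraka_Q$ with the following properties.
\begin{itemize}
\item The simple roots are positive multiples of $t_1-t_2,\dots,t_{p-1}-t_p,t_p$. The $j$-th one is the only one which does not occur in the Levi subgroup of $P_{F_j}$.
\item The weights on $U_j$ are $(t_l+t_{l'})/2$ with $l\le l'\le j$. For $i\le j$, the subspace $U_j\cap W_i$ is the sum of the weight spaces with $l\le i$.
\item The sum of the weights on $N_Q$ is $\rho_1t_1+\dots+\rho_pt_p$, with all $\rho_l>0$.
\end{itemize}
Moreover, $N_Q/W_p$ acts faithfully on $U_p$.

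We use the partition of Langlands and Arthur \cite[Lemma 6.4]{Ar1}, in the form given by Saper \cite{Sap} for all arithmetic groups.

\begin{thm}[Arthur, Saper]\label{tiling}
There are maps $H_Q\colon D\to\fraka_Q$ and subsets $\Omega_Q\subset D$, depending $\Gamma$-equivariantly on $Q$, with the following properties.
\begin{enumerate}
\item The map $H_Q$ is the logarithm of the $A_Q$-coordinate in the horospherical decomposition, up to an additive constant.
\item The set $\Omega_Q$ is stable under $\Gamma_QN_QA_Q$ and relatively compact modulo this group.
\item For each rational parabolic subgroup $P$, including $G$, the space $D$ is the disjoint union over $Q\subset P$ of the sets
\[
\{x\in\Omega_Q\mid \alpha(H_Q(x))>0\text{ for all simple roots $\alpha$ of $\fraka_Q$ in the Levi subgroup of $P$}\}.
\]
\end{enumerate}
\end{thm}

A fundamental domain for $\Gamma_Q$ in $\Omega_Q$ thus consists of points
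\begin{equation}\label{coord}
x=n\exp(t)\,q\,o,\qquad H_Q(x)=t,\qquad d\mu=e^{-\sum\rho_lt_l}\,dn\,dt\,dq,
\end{equation}
where $t$ runs over $\fraka_Q$, and $n$ and $q$ run over fixed bounded subsets of $N_Q$ and of the Levi subgroup.
For $0\le i\le j\le p$, let $D(Q,i,j)$ be the subset of $\Omega_Q$ defined by
\[
t_1>\dots>t_i>0\ge t_{i+1}>\dots>t_j,\qquad t_{j+1}>\dots>t_p>0.
\]
Theorem \ref{tiling} gives
\begin{equation}\label{partition}
D=\coprod_QD(Q,p,p),\qquad D=\coprod_{Q\subset P_F}\ \coprod_{i=0}^{j}D(Q,i,j).
\end{equation}
In the second decomposition $F$ is fixed, and $j$ is its position in the chain of $Q$.

\section{Holomorphic discrete series representations}

\subsection{Formal degrees and Bergman kernels}

Fix an invariant measure on $F$.
Let $\sigma$ be an irreducible representation of a finite covering of $K_F$.
If $\sigma$ is sufficiently positive, the square-integrable holomorphic sections of the associated bundle on $F$ form a holomorphic discrete series representation $\pi_\sigma$.
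Its $K_F$-finite vectors are $\sigma\otimes\C[v]$, and its formal degree is a polynomial in the highest weight of $\sigma$, by Harish-Chandra \cite{HC}.
We denote this polynomial by $d_F(\sigma)$ for every $\sigma$, and extend it additively to reducible $\sigma$.
Put
\begin{equation}\label{chi}
\chi_F(\tau)=\vol(X_F)\,d_F\bigl(\tau|_{K_F}\otimes\omega_F^{-1/2}\bigr).
\end{equation}
This does not depend on the measure, and equals $\dim\tau$ when $F$ is a point.
The function $\chi_F(\tau_k)$ is a polynomial in $k$ which is positive for large $k$.

For a subgroup $\Lambda\subset\Gamma$, put
\[
B_\Lambda(x)=\sum_f|f(x)|^2,
\]
where $f$ runs over an orthonormal basis of the square-integrable holomorphic sections of $V_{\tau_k}$ on $\Lambda\bs D$.
For large $k$ and $\Lambda=\Gamma$, these sections are the cusp forms, so that
\begin{equation}\label{trace}
\dim S(\Gamma,\tau_k)=\int_{\Gamma\bs D}B_\Gamma\,d\mu.
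\end{equation}
For large $k$ the reproducing kernel on $D$ is integrable, and Godement's formula \cite{God} reads
\begin{equation}\label{godement}
B_\Lambda(go)=\sum_{\gamma\in\Lambda}\psi_k(g^{-1}\gamma g).
\end{equation}
Here, $\psi_k$ is $d_D(\tau_k)/\dim\tau$ times the trace of the matrix coefficient of $\pi_{\tau_k}$ on its minimal $K$-type.
This matrix coefficient is given by $\tau_k$ applied to the canonical automorphy factor.
In the Cartan decomposition, the factor coming from $\kappa$ has absolute value a product of negative powers of hyperbolic cosines.
Hence
\begin{equation}\label{decay}
|\psi_k(g)|\le Ck^Ce^{Cr}(\cosh cr)^{-k},\qquad r=d(o,go).
\end{equation}

\subsection{Representations of the Jacobi group}

Let $F\ne D$ and put $B_F=B_{\Gamma_U}$.
For a linear form $T$ on $U$, let $\cH_T$ be the Hilbert space of holomorphic sections of $V_{\tau_k}$ which satisfy
\[
u^{-1}f(ux)=\e(T(u))f(x)\qquad(u\in U)
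\]
and are square-integrable on $\Gamma_U\bs D$.
Let $B_T$ be the sum of $|f|^2$ over an orthonormal basis of $\cH_T$.
The group $J_F$ acts unitarily on $\cH_T$, so $B_T$ is a function of $y=\Phi_F(x)$.
Put $h_F=\Delta\circ\Phi_F$.

\begin{prop}\label{jacobi}
For large $k$, the following hold.
\begin{enumerate}
\item We have $\cH_T=0$ unless $T\in C_F^*$. In particular, $B_F=\sum_{T\in\mathcal T_F}B_T$.
\item For $T\in\mathcal T_F$ we have
\[
\int_{\Gamma'_F\bs D}B_T\,h_F^s\,d\mu=\chi_F(\tau_k)\,g_k(s)\,\Pf(T)\,\Delta^*(T)^{-s},
\]
where $g_k$ does not depend on $T$ and $g_k(0)=1$.
\item On any fixed disc in $\C$, the function $g_k$ is holomorphic for large $k$, and $g_k(s)=(c_0k^{\dim U})^s(1+o(1))$ uniformly, with a constant $c_0>0$.
\end{enumerate}
\end{prop}

\begin{proof}
We trivialize the bundles by frames invariant under translations in $(z,w,v)$.
Let $\delta(v)$ be the Euclidean distance from $v$ to the boundary of $F$.
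We use three standard properties of the Siegel domain realization \cite[Chap.~III]{Sat}.
The Hermitian metric of $V_\tau$ and its inverse are bounded by a polynomial in $|y|$, $\Delta(y)^{-1}$, $|w|$ and $\delta(v)^{-1}$.
The frame of $V_\kappa$ has squared norm $\Delta(y)^\beta\phi(v)$ with $\beta>0$ and $0<\phi(v)\le C\delta(v)^c$, and $\mu$ has the reciprocal density up to a constant.
Finally, $T(L_v(w))\ge c\,\delta(v)^C|w|^2$ for fixed $T\in C_F^*$.

An element of $\cH_T$ has the form $\e(T(z))\varphi(w,v)$.
Its squared norm is a constant times
\begin{equation}\label{norm}
\int|\varphi(w,v)|_{(y,w,v)}^2\,\bigl(\Delta(y)^\beta\phi(v)\bigr)^{k-1}e^{-4\pi T(y)-4\pi T(L_v(w))}\,dy\,dw\,dv,
\end{equation}
where the norm is that of $V_\tau$.
If $T\notin C_F^*$, there is a non-zero $y_1\in\overline{C_F}$ with $T(y_1)\le0$.
As $\Delta(y+ry_1)$ grows like a positive power of $r$, the integral diverges for large $k$ unless $\varphi=0$.
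This proves (1).

Let $T\in C_F^*$.
For large $k$, the integral (\ref{norm}) converges for every polynomial $\varphi$.
Indeed, it converges for constant $\varphi$ by the bounds above.
Multiplication by polynomials in $v$ is bounded.
Polynomials in $w$ are harmless because the bound for $L_v$ holds in the uniform form $T(L_v(w))\ge c|w|^2$.
To see this, recall that $T(L_v(w))=\re\langle(1-\nu_v)^{-1}w,w\rangle$ for a positive definite Hermitian form depending on $T$ and an $\R$-linear contraction $\nu_v$, and that this is at least $\langle w,w\rangle/2$.
The lower bound on $k$ does not depend on $T$, since $G_F^\ell$ is transitive on $C_F^*$.
Using the central circle of $K_F$, we conclude that the $K_F$-finite vectors of $\cH_T$ are $\tau_k\otimes\C[w]\otimes\C[v]$.

By the Stone--von Neumann theorem, $\cH_T=\mathcal S_T\otimes\cH'$.
Here, $\mathcal S_T$ is the Schr\"odinger--Weil representation, with $K_F$-finite vectors $\omega_F^{1/2}\otimes\C[w]$, and $\cH'$ is a unitary representation of a double covering of $G_F$.
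This is the usual theta decomposition of Jacobi forms.
Dividing the characters, which are formal series graded by the central circle, we see that $\cH'$ has the $K_F$-character of $\tau_k\otimes\omega_F^{-1/2}\otimes\C[v]$.
A $K_F$-type $\sigma$ of lowest degree generates a lowest weight module, which is $\pi_\sigma$ because $k$ is large.
Removing it and repeating the argument, we obtain
\[
\cH_T\cong\bigoplus_\sigma\mathcal S_T\otimes\pi_\sigma,
\]
where $\sigma$ runs over the constituents of $\tau_k|_{K_F}\otimes\omega_F^{-1/2}$ with multiplicities.

Give $\Gamma_W/\Gamma_U$ covolume one in $W/U$.
The formal degree of $\mathcal S_T|_W$ modulo $U$ is then $\Pf(T)$.
Integrating the square of a matrix coefficient over $W/U$ and then over $G_F$, we find that $\mathcal S_T\otimes\pi_\sigma$ has formal degree $\Pf(T)d_F(\sigma)$.
After integration in $y$, the space $\cH_T$ is a closed invariant subspace of the $L^2$-sections of a homogeneous Hermitian bundle on $J_F/K_FU$.
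By Schur orthogonality, the trace of its reproducing kernel on the diagonal is the sum of these formal degrees.
The quotient of $J_F/K_FU$ by $\Gamma'_F$ has volume $\vol(X_F)$.
This proves the formula in (2) for $s=0$.

Let $\lambda_T$ be the image of $B_T\,d\mu$ under $\Phi_F\colon\Gamma_F'\bs D\to C_F$, normalized to be a probability measure.
These measures depend $G_F^\ell$-equivariantly on $T$.
Thus $\int\Delta^s\,d\lambda_T=g_k(s)\Delta^*(T)^{-s}$ with $g_k$ independent of $T$, which gives (2).

To prove (3), fix $T$ and evaluate $B_T$ at $w=v=0$.
Up to a constant, $\lambda_T$ is
\[
\sum_\varphi|\varphi(0,0)|_y^2\;\Delta(y)^{\beta(k-1)}e^{-4\pi T(y)}\,dy.
\]
We have $|\xi|_{gy}=|g^{-1}\xi|_y$ for a fixed finite dimensional representation of $G_F^\ell$, and the dilations of $C_F$ come from the center of $G_F^\ell$.
Hence $|\xi|_{ky}/|\xi|_{ky_0}$ and its inverse are bounded by a polynomial in $|y|$ and $\Delta(y)^{-1}$, uniformly in $k$ and $\xi\ne0$.
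Now replace $y$ by $ky$.
The function $\beta\log\Delta(y)-4\pi T(y)$ is strictly concave and tends to $-\infty$ at the boundary and at infinity.
By Laplace's method, the rescaled measures concentrate at its maximum $y_*$, and their integrals of $\Delta^s$ tend to $\Delta(y_*)^s$ uniformly on discs.
This proves (3).
\end{proof}

\subsection{Constant terms of Bergman kernels}

\begin{lem}\label{average}
Let $\Lambda\subset\Gamma_{P_F}$ be a group of unipotent elements which contains $\Gamma_U$ and is normalized by $\Gamma_W$.
Suppose that every element of $\Lambda$ centralizing $U$ lies in $W$.
Then
\[
\int_{\Gamma_W\bs W}B_\Lambda(nx)\,dn=B_F(x),
\]
where $dn$ has total mass one.
\end{lem}

\begin{proof}
There is nothing to prove if $F=D$.
Otherwise, (\ref{godement}) and Proposition \ref{jacobi} give
\[
B_\Lambda(x)=\sum_{\gamma\in\Gamma_U\bs\Lambda}\ \sum_{T\in\mathcal T_F}b_T(\gamma,x),\qquad
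b_T(\gamma,x)=\sum_f\langle\gamma^{-1}f(\gamma x),f(x)\rangle,
\]
where $f$ runs over an orthonormal basis of $\cH_T$.
The outer and inner sums converge locally uniformly.
For $u\in U$, we have
\[
b_T(\gamma,ux)=\e\bigl(T(\gamma u\gamma^{-1})-T(u)\bigr)\,b_T(\gamma,x).
\]
The average over $\Gamma_U\bs U$ therefore retains only the terms in which $\gamma$ fixes $T$.
The stabilizer of $T$ in the automorphism group of the cone is compact.
As $\gamma$ is unipotent, it then centralizes $U$, and so lies in $W$.

For $\gamma,n\in W$, the element $u(\gamma,n)=n^{-1}\gamma n\gamma^{-1}$ lies in $U$, and
\[
b_T(\gamma,nx)=b_T(n^{-1}\gamma n,x)=\e\bigl(T(u(\gamma,n))\bigr)\,b_T(\gamma,x).
\]
Since $T([\cdot,\cdot])$ is non-degenerate, this character of $n$ is non-trivial unless $\gamma\in U$.
Only the trivial coset survives the average over $\Gamma_W\bs W$.
\end{proof}

\section{Bergman kernels on the tiles}

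In this section we fix $Q$ and its chain $F_0,\dots,F_p$.
Write $B_i=B_{F_i}$ and $h_i=h_{F_i}$, where $B_0$ is the constant $d_D(\tau_k)$ and $h_0=1$.
On $\Omega_Q$, the function $h_j$ is a constant times $\exp(\nu_1t_1+\dots+\nu_jt_j)$, with positive numbers $\nu_l$ depending on $j$.
Put $t^+=\max(t_1,0)$, and $t^+=0$ if $p=0$.

We treat two cases together.
\begin{itemize}
\item[(A)] $i=j=p$, \quad $\Lambda_1=\Gamma$, \quad $\Lambda_2=\Gamma\cap N_Q$.
\item[(B)] $0\le i\le j\le p$ and $j\geq1$, \quad $\Lambda_1=\Gamma\cap U_j$, \quad $\Lambda_2=\Gamma\cap U_j\cap W_i$.
\end{itemize}
In both cases $\Lambda_2$ is normal in $\Gamma_Q$ and satisfies the hypotheses of Lemma \ref{average} for $F=F_i$.

\subsection{Pointwise estimates}

\begin{lem}\label{short}
There is $\varepsilon>0$ such that the following hold for all $x\in D(Q,i,j)$.
\begin{enumerate}
\item The number of $\gamma\in\Lambda_1$ with $d(x,\gamma x)\le r$ is at most $Ce^{C(r+t^+)}$.
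\item If $\gamma\in\Lambda_1$ and $d(x,\gamma x)<\varepsilon$, then $\gamma\in\Lambda_2$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $x=go$ with $g=n\exp(t)q$ as in (\ref{coord}).

In case (A), we have $d(o,x)\le C(1+t^+)$.
Thus (1) follows from the exponential bound for the volume of balls.
For (2), note that $\exp(-t)g$ is bounded, since $t$ is dominant.
Consider a sequence of pairs $(x,\gamma)$ with $d(x,\gamma x)\to0$.
The eigenvalues of $\gamma$ in a faithful rational representation are algebraic integers whose absolute values tend to one.
There are only finitely many possible characteristic polynomials, so the eigenvalues are eventually roots of unity, and $\gamma$ is unipotent by neatness.
Every limit of $g^{-1}\gamma g$ is then a unipotent element of $K$.
Hence $\Ad(\exp(-t))\log\gamma\to0$.
The vectors $\log\gamma$ lie in a fixed rational lattice, and $\Ad(\exp(-t))$ does not contract their components in the Lie algebra of the opposite parabolic subgroup.
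These components eventually vanish, and $\gamma\in N_Q$.

In case (B), identify $U_j$ with its Lie algebra.
All weights on $U_j$ are at most $t^+$, so that $|\Ad(g^{-1})u|\ge ce^{-t^+}|u|$.
Since $d(x,ux)\le r$ implies $|\Ad(g^{-1})u|\le Ce^{Cr}$, we obtain (1).
If $u\in\Lambda_1\setminus\Lambda_2$, its image in $U_j/(U_j\cap W_i)$ is a non-zero vector of a fixed lattice.
The weights on this quotient are $(t_l+t_{l'})/2$ with $i<l\le l'\le j$, and they are non-positive on $D(Q,i,j)$.
As $n$ and $q$ are bounded, we get $|\Ad(g^{-1})u|\ge c$.
This gives (2).
\end{proof}

\begin{lem}\label{pointwise}
For $x\in D(Q,i,j)$, we have
\begin{align}
B_{\Lambda_1}(x)&\le Ck^Ce^{Ct^+},\label{e1}\\
|B_{\Lambda_1}(x)-B_{\Lambda_2}(x)|&\le Ce^{-ck}e^{Ct^+},\label{e2}\\
B_{\Lambda_1}(x)+B_i(x)&\le C\exp(-ce^{t^+})\qquad\text{if }t^+\ge2\log k.\label{e3}
\end{align}
The bound (\ref{e1}) also holds for $B_i$.
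\end{lem}

\begin{proof}
The bounds (\ref{e1}) and (\ref{e2}) follow from (\ref{godement}), (\ref{decay}) and Lemma \ref{short}.
As $\Gamma_{U_i}\subset\Lambda_1$, the same argument gives (\ref{e1}) for $B_i$.
It also gives (\ref{e1}) at all points within distance one of $x$.

Suppose that $t^+\ge2\log k$, so that $i\geq1$, and write $x=go$ as before.
Fix $u_0\in\Gamma\cap C_1$.
Let $f$ be one of the sections occurring in $B_{\Lambda_1}$ or $B_i$.
Its Fourier--Jacobi expansion, along $U_j$ or $U_i$ respectively, involves only indices $T$ in the open dual cone.
For these, $T(u_0)$ is a positive integer.
The function
\[
f_x(\zeta)=\exp(-\zeta u_0)\,f(\exp(\zeta u_0)x),
\]
with values in the fiber at $x$, is therefore a power series in $\e(\zeta)$ without constant term.

We have $|\Ad(g^{-1})u_0|\le Ce^{-t_1}$.
Put $\eta=c_1e^{t_1}$ with a small constant $c_1>0$.
For $\zeta=\xi-\sqrt{-1}\,\eta$ with $0\le\xi\le1$, the element $g^{-1}\exp(\zeta u_0)g$ lies in a small fixed neighborhood of $1$ in $\mathbf G(\C)$.
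Hence $\exp(\zeta u_0)x$ is a point of $D$ within distance one of $x$, and the map between the fibers given by $\exp(-\zeta u_0)$ has norm at most $C^k$.
The Cauchy--Schwarz inequality and Parseval's formula give
\[
|f(x)|^2\le Ce^{-4\pi\eta}\int_0^1|f_x(\xi-\sqrt{-1}\,\eta)|^2\,d\xi.
\]
Summing over $f$ and using (\ref{e1}), we bound the left-hand side of (\ref{e3}) by $C^ke^{Ct_1}e^{-4\pi\eta}$.
This implies (\ref{e3}), because $e^{t_1}\ge k^2$.
\end{proof}

\subsection{Integrals over the tiles}

\begin{prop}\label{replace}
There is $s_1>0$, independent of $k$, such that
\begin{align}
\int_{\Gamma_Q\bs D(Q,p,p)}(B_\Gamma-B_p)\,d\mu&=O(e^{-ck}),\label{r1}\\
\int_{\Gamma_Q\bs D(Q,i,j)}(B_j-B_i)\,h_j^s\,d\mu&=O(e^{-ck})\qquad(\re s>s_1).\label{r2}
\end{align}
The integral of each term converges absolutely, and (\ref{r2}) is locally uniform in $s$.
\end{prop}

\begin{proof}
If $j=0$, the formula (\ref{r2}) is trivial.
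Otherwise we are in case (A), where we put $s=0$, or in case (B).
Choose $s_1$ with $s_1\nu_l>\rho_l$ for all $l\le j$.
In the coordinates (\ref{coord}), the measure $|h_j^s|\,d\mu$ then has finite mass in the variables $t_{i+1},\dots,t_p$.
The part where $t^+\le r$ has mass $O(e^{Cr})$.

By (\ref{e3}), the part where $t^+\ge2\log k$ contributes $O(e^{-ck})$.
On the remaining part, (\ref{e2}) allows us to replace $B_{\Lambda_1}$ by $B_{\Lambda_2}$ with an error $O(k^Ce^{-ck})$.
This part and the function $h_j$ are invariant under $W_i$, which is a normal subgroup of $Q$ contained in $N_Q$.
We may thus replace $B_{\Lambda_2}$ by its average over $\Gamma_{W_i}\bs W_i$.
This average is $B_i$ by Lemma \ref{average}.
\end{proof}

For $\re s>s_1$, put
\[
M_k(Q,i,j;s)=\int_{\Gamma_Q\bs D(Q,i,j)}B_i\,h_j^s\,d\mu.
\]

\begin{prop}\label{lagrange}
\begin{enumerate}
\item The function $M_k(Q,i,j;s)$ is the product of an entire function, which is $O(k^C)$ on each disc, and a rational function independent of $k$ whose poles are positive real numbers.
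\item If $i<p$, we have $\sum_{j=i}^pM_k(Q,i,j;0)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
The function $B_i$ factors through $\Phi_{F_i}$, and the subgroup of $A_Q$ defined by $t_1=\dots=t_i=0$ acts trivially on $U_i$.
In the coordinates (\ref{coord}), the function $B_i$ is therefore independent of $t_{i+1},\dots,t_p$.
Integration in these variables gives
\begin{equation}\label{factor}
M_k(Q,i,j;s)=A_{k,i,j}(s)\prod_{l=i+1}^{j}\Bigl(\sum_{l'=l}^{j}(s\nu_{l'}-\rho_{l'})\Bigr)^{-1}\prod_{l=j+1}^{p}\Bigl(\sum_{l'=j+1}^{l}\rho_{l'}\Bigr)^{-1},
\end{equation}
where, for a constant $c_j>0$,
\[
A_{k,i,j}(s)=c_j^s\int_{t_1>\dots>t_i>0}B_i\;e^{\sum_{l\le i}(s\nu_l-\rho_l)t_l}\,dn\,dq\,dt_1\cdots dt_i.
\]
By Lemma \ref{pointwise}, the last integral is entire and is $O(k^C)$ on each disc.
This proves (1).

The value $A_{k,i,j}(0)$ does not depend on $j$; call it $A$.
Put $\sigma_l=\rho_1+\dots+\rho_l$ and $\sigma_0=0$.
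These numbers are distinct, and (\ref{factor}) becomes
\[
M_k(Q,i,j;0)=A\prod_{i\le l\le p,\ l\ne j}(\sigma_l-\sigma_j)^{-1}.
\]
The sum of these products over $j$ is, up to sign, the sum of the residues of $\prod_{l=i}^p(\sigma_l-z)^{-1}$.
It vanishes when there are at least two factors.
\end{proof}

\section{Cusp forms}

\subsection{Hilbert polynomials}\label{hilbert}

Let $\overline X$ be a smooth projective toroidal compactification of $\Gamma\bs D$ whose boundary $\partial$ has normal crossings.
Let $\overline V_\tau$ be the canonical extension of the automorphic bundle.
By Mumford \cite[\S3]{Mum}, we have
\[
S(\Gamma,\tau_k)=H^0\bigl(\overline X,\overline V_\tau(-\partial)\otimes\overline V_\kappa^{\,\otimes k}\bigr),\qquad \overline V_\kappa=K_{\overline X}(\partial),
\]
and $\overline V_\kappa$ is the pullback of an ample line bundle on the Baily--Borel compactification.
Pushing forward to the latter, we see that $\dim S(\Gamma,\tau_k)$ is a polynomial in $k$ for large $k$.

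\subsection{Special values of the zeta functions}

For a rational boundary component $F$, put
\[
M_{F,k}(s)=\sum_{Q}\sum_{i=0}^jM_k(Q,i,j;s).
\]
Here, $Q$ runs over the finitely many $\Gamma_{P_F}$-classes of rational parabolic subgroups contained in $P_F$, and $j$ is the position of $F$ in the chain of $Q$.

\begin{prop}\label{zeta}
The series $Z_F(s)$ converges for large $\re s$ and continues meromorphically to $\C$, with poles only on the positive real axis.
Moreover,
\[
M_{F,k}(0)=\chi_F(\tau_k)\,Z_F(0)+O(e^{-ck}).
\]
\end{prop}

\begin{proof}
For $F=D$, we have $M_{D,k}=d_D(\tau_k)\vol(\Gamma\bs D)=\chi_D(\tau_k)$.
Suppose that $F\ne D$.
Since $\overline\Gamma_F$ acts freely on $\mathcal T_F$, Proposition \ref{jacobi} gives
\[
\int_{\Gamma_{P_F}\bs D}B_F\,h_F^s\,d\mu=\chi_F(\tau_k)\,g_k(s)\,Z_F(s).
\]
All terms are positive for real $s$.
By (\ref{partition}) and Proposition \ref{replace}, the left-hand side converges for large $\re s$ and equals $M_{F,k}(s)+O(e^{-ck})$.
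In particular, $Z_F$ converges there.

Put $Z_{F,k}=M_{F,k}/(\chi_F(\tau_k)g_k)$, and fix a closed disc of radius one, with center $s_2$, in this half plane of convergence.
By Proposition \ref{jacobi} (3), we have $Z_{F,k}=Z_F+O(e^{-ck})$ on this disc.
Let $R(s)$ be a common denominator, with only positive real zeros, of the rational functions in Proposition \ref{lagrange}.
For any fixed $r>1$ and large $k$, the function $RZ_{F,k}$ is holomorphic and $O(k^C)$ on $|s-s_2|\le2r$.
Hadamard's three circles theorem now shows that
\[
R(s)\bigl(Z_{F,k+1}(s)-Z_{F,k}(s)\bigr)=O(e^{-ck})\qquad(|s-s_2|\le r),
\]
with constants depending on $r$.
Hence $RZ_{F,k}$ converges exponentially fast on every disc to an entire function, which continues $RZ_F$.
As $R(0)\ne0$ and $g_k(0)=1$, the last assertion follows.
\end{proof}

\subsection{Main theorem}

\begin{thm}\label{main}
Let $\Gamma$ be a neat arithmetic subgroup of an almost $\Q$-simple group of Hermitian type, and let $\tau$ be an irreducible representation of $K$.
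Then
\begin{equation}\label{formula}
\dim S(\Gamma,\tau_k)=\sum_FZ_F(0)\,\vol(X_F)\,d_F\bigl(\tau_k|_{K_F}\otimes\omega_F^{-1/2}\bigr)
\end{equation}
for all sufficiently large $k$, where $F$ runs over the $\Gamma$-classes of rational boundary components including $D$.
The formula holds for all $k\ge0$ in each of the following cases.
\begin{enumerate}
\item We have $H^q(\overline X,\overline V_{\tau_k}(-\partial))=0$ for all $q>0$ and $k\ge0$.
\item The representation $\tau$ is a character with $\tau^u=\kappa^{u'}$ for some integers $u'>u>0$.
\end{enumerate}
\end{thm}

\begin{proof}
By (\ref{trace}), (\ref{partition}) and (\ref{r1}), we have
\[
\dim S(\Gamma,\tau_k)=\sum_QM_k(Q,p,p;0)+O(e^{-ck}),
\]
where $Q$ runs over the $\Gamma$-classes of rational parabolic subgroups and $p$ is the length of the chain of $Q$.
The $\Gamma$-classes of pairs $(F,Q)$ with $Q\subset P_F$ correspond to the pairs formed by a $\Gamma$-class of $Q$ and an index $0\le j\le p$.
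Proposition \ref{lagrange} (2) therefore gives
\[
\sum_FM_{F,k}(0)=\sum_Q\sum_{i=0}^p\sum_{j=i}^pM_k(Q,i,j;0)=\sum_QM_k(Q,p,p;0).
\]
Together with Proposition \ref{zeta}, this yields
\[
\dim S(\Gamma,\tau_k)=\sum_FZ_F(0)\,\chi_F(\tau_k)+O(e^{-ck}).
\]
By (\ref{chi}) and Section \ref{hilbert}, the dimension and the sum are polynomials in $k$ for large $k$.
They are therefore equal.

In case (1), the dimension is an Euler characteristic, and hence a single polynomial in $k$, for all $k\ge0$.
Thus (\ref{formula}) holds in this range.
In case (2), we have
\[
\overline V_{\tau_k}(-\partial)=K_{\overline X}\otimes\overline V_\tau\otimes\overline V_\kappa^{\,\otimes(k-1)}.
\]
The product of the last two factors is numerically $u'/u+k-1$ times $\overline V_\kappa$, so it is nef and big for $k\geq0$.
The Kawamata--Viehweg vanishing theorem reduces this case to (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro}]
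Apply case (2) to the character of weight $k>g$, with no further twist by $\kappa$.
A boundary component $F$ of rank $n-j>0$ has the same multiplicities $a,b$ as $D$, and so has genus $g-ja$.
The generic norm of $D$ restricts to that of $F$.
Hence weights are preserved by restriction, $\omega_F$ has weight $ja$, and $\tau\otimes\omega_F^{-1/2}$ has weight $k'=k-ja/2$.
With our normalization of the measure, the formal degree in weight $k'$ is
\[
\pi^{-\dim F}\prod_{l=0}^{n-j-1}\frac{\boldsymbol\Gamma(k'-la/2)}{\boldsymbol\Gamma(k'-la/2-\dim F/(n-j))}
\]
by \cite{FK}.
If $F$ is a point, the factor $\chi_F(\tau)$ is $1$.
Finally, $\dim W/U=2jm_j$, so that $\Pf(T)=c_F\det(T)^{m_j}$ and $Z_F(0)=c_F\zeta_F(-m_j)$.
\end{proof}

\begin{rem}
We compare the formula with three classical cases.
For a modular curve, each cusp contributes $\zeta(0)=-1/2$.
For a two dimensional ball quotient, a cusp resolved by an elliptic curve $E$ contributes $-E^2\zeta(-1)=E^2/12$, as the Riemann--Roch theorem requires.

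The principal congruence subgroup of level $N\ge3$ in $\Sp_4(\Z)$ has $\frac12N^4\prod_{\ell\mid N}(1-\ell^{-4})$ one dimensional cusps.
For each of them $Z_F(0)=2N\zeta(-1)$, and in weight $k$ we have $\chi_F=\frac1{24}(k-\frac32)N^3\prod_{\ell\mid N}(1-\ell^{-2})$.
Their total contribution is
\[
-2^{-6}3^{-2}(2k-3)\,N^8\prod_{\ell\mid N}(1-\ell^{-2})(1-\ell^{-4}),
\]
which is the corresponding term in \cite{Mor}.
\end{rem}

\begin{rem}
For the exceptional tube domain in $\Q$-rank three, we have $(n,a,b)=(3,8,0)$.
For $k>18$, the cusps of dimensions $10$, $1$ and $0$ contribute through $\zeta_F(-16)$, $\zeta_F(-8)$ and $\zeta_F(0)$.
The first of these is a multiple of a trivial zero of the Riemann zeta function.
The dimension therefore differs from the volume term by a polynomial of degree at most one in $k$.

For the orthogonal group of signature $(2,r)$ with $r\geq3$, a one dimensional cusp contributes a multiple of $(k-r/2)\,\zeta(2-r)$.
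If $r$ is even, the correction to the volume term is thus independent of the weight $k>r$.
\end{rem}

\begin{rem}
Neatness is used in Lemma \ref{short}.
For groups with torsion, quasi-unipotent elements give further terms, which we do not compute.
For vector valued forms of small weight, (\ref{formula}) depends on the vanishing in Theorem \ref{main} (1); see \cite{Lan} for vanishing theorems of this kind.
\end{rem}

\end{document}
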